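# Almost global existence for three-dimensional gravity-capillary waves without decay at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider three-dimensional water waves with gravity and surface tension above a flat bottom. For every $M$, data of size $\varepsilon$ in an unweighted Sobolev space of sufficiently high order give a solution which stays small up to time $\varepsilon^{-M}$. This holds for all values of the physical parameters, although the system has three-wave resonances and may have small solitary waves.

## 1. Introduction

Let an ideal fluid fill the layer $\{(x,y)\in\mathbf R^2\times\mathbf R:\,-1<y<\eta(t,x)\}$. Its velocity is the gradient of a harmonic function whose normal derivative vanishes on the bottom. Call $\psi$ the trace of this function on the free surface and $G(\eta)$ the Dirichlet–Neumann operator. The equations of motion are

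$$
\begin{cases}\partial_t\eta=G(\eta)\psi,\\[2pt]
\partial_t\psi=-g\eta+\operatorname{div}\dfrac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}-\dfrac{|\nabla\psi|^2}2+\dfrac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}.\end{cases}\tag{1.1}
$$

### 1.1. Assumptions

The depth and the surface tension have been scaled to $1$. The remaining parameter $g>0$ is arbitrary, and all constants may depend on it. We impose no weight, symmetry or non-resonance condition.

### 1.2. Main result

For small *localized* data, global solutions are known in several settings. In infinite depth they were obtained by Germain–Masmoudi–Shatah [GMS], Wu [Wu] and, with both gravity and surface tension, Deng–Ionescu–Pausader–Pusateri [DIPP]. Wang [Wa] treated finite depth when only one of the two forces is present.

Without localization there is no uniform decay in time. For pure gravity waves in deep water, Zheng [Zh] proved almost global existence, and Ifrim–Pineau–Tataru [IPT] recently proved global existence. That system has no nontrivial three-wave resonances. Surface tension creates them, and the long-time results we know without localization then give a fixed power of $\varepsilon^{-1}$. On the torus, for almost every value of the parameter, Ionescu–Pusateri [IP] reach $\varepsilon^{-5/3+}$ and Feola–Montalto–Murgante [FMM] reach $\varepsilon^{-2}$.

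We show that on the plane every power is reached.

**Theorem 1.1.** *Let $g>0$ and let $M\ge2$ be an integer. There are $s\ge20$ and $\varepsilon_0>0$ with the following property. If $(\eta_0,\psi_0)\in H^{s+1}\times H^{s+1/2}(\mathbf R^2)$ and*

$$\|\eta_0\|_{H^{s+1}}+\|\nabla\psi_0\|_{H^{s-1/2}}\le\varepsilon\le\varepsilon_0,$$

*then (1.1) has a unique solution in $C([0,\varepsilon^{-M}];H^{s+1}\times H^{s+1/2})$ with these data. On this interval,*

$$\|\eta\|_{H^{15}}+\|\nabla\psi\|_{H^{14}}\le\varepsilon^{1-1/M},\qquad \big\|\mathbf 1_{|D|\ge\varepsilon^{-1/M}}(\eta,\nabla\psi)\big\|_{H^1}\le\varepsilon^M .$$

**Remark 1.2.** (i) By the second estimate, the resonances do not carry the energy to high frequencies on this time scale.

(ii) For $g<3$ there are fully localized solitary waves of arbitrarily small energy [BGSW]. For $g>3$ the dispersion relation has a circle of inflection points and a second harmonic resonance. We do not claim that the solution stays close to a linear wave.

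(iii) The index $s$ depends on $M$, and we do not obtain global existence. Infinite depth is not covered, because the proof needs long waves to have bounded speed.

### 1.3. Strategy of the proof

About the low frequencies we retain one fact: their energy is locally conserved and travels slowly. We then show that waves of higher frequency follow straight lines, up to a controlled defect, during a time which depends on the frequency. Raising the frequency by a large constant factor multiplies this time by $\varepsilon^{-1/10}$. After finitely many steps we reach the time $\varepsilon^{-M}$ and find a band of frequencies which stays almost empty. Above this band we use conservation of wave action and a local smoothing estimate.

The main difficulty is that long waves are not a perturbation of the free flow of short waves. In place of Strichartz estimates we use bilinear and trilinear inequalities which require only approximate transport of densities.

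Several tools come from earlier work.

- Adding estimates over frequency-dependent time intervals is the method of Burq–Gérard–Tzvetkov [BGT], used for water waves by Alazard–Burq–Zuily [ABZ2].
- Lemma 4.2 adapts Guth's proof [Gu] of the multilinear Kakeya inequality of Bennett–Carbery–Tao [BCT].
- The use of density-flux identities and bilinear estimates for non-localized data comes from Ifrim–Tataru [IT].
- The appendix combines time derivatives, as in Rousset–Tzvetkov [RT], with a multiplier of Doi's type [Do].

## 2. Preliminaries

### 2.1. The Cauchy problem

For $\sigma>3$, data in $H^{\sigma+1/2}\times H^\sigma$ with $\inf(1+\eta_0)>0$ give a unique maximal solution, continuous in that space [ABZ1]. It can be continued as long as $\|\eta\|_{W^{3,\infty}}$, $\|\nabla\psi\|_{W^{2,\infty}}$ and $\|(1+\eta)^{-1}\|_{L^\infty}$ stay bounded [PN, Theorem 1.3].

As Zakharov observed, (1.1) is the canonical system of

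$$H=\frac12\int\big(\psi G(\eta)\psi+g\eta^2\big)+\int\big(\sqrt{1+|\nabla\eta|^2}-1\big).$$

Its cubic part is $\frac12\int\eta\,(|\nabla\psi|^2-(G_0\psi)^2)$, where $G_0=|D|\tanh|D|$ [CS].

### 2.2. Expansion of the Hamiltonian

Set $\omega(\xi)=((g+|\xi|^2)|\xi|\tanh|\xi|)^{1/2}$ and

$$U=\Big((g-\Delta)^{1/2}\eta,\ \big(\tfrac{\tanh|D|}{|D|}\big)^{1/2}\nabla\psi\Big),\qquad u=(g-\Delta)^{1/2}\eta+iG_0^{1/2}\psi .$$

We identify $U$ and $u$. This identification is an isometry for $(f,h)=\operatorname{Re}\int f\bar h$, and its symbol is smooth for $\xi\ne0$. Near $\xi=0$ we always use $U$.

Let $\mathcal K=L^2((-1,0);\mathbf R^3)$. A *chain* is a form

$$\int\Big\langle S_1f_1,\ (S_2f_2)\,T_2\big((S_3f_3)\cdots T_{n-2}((S_{n-1}f_{n-1})\,S_nf_n)\big)\Big\rangle_{\mathcal K}\,dx.$$

Here the $S_j,T_j$ are operators of order $0$, the functions $S_2f_2,\dots,S_{n-1}f_{n-1}$ are scalar, and the $T_j$ act on $\mathcal K$-valued functions.

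**Lemma 2.1.** *For $U$ small in $H^2$, $H=\frac12\|U\|_{L^2}^2+\sum_{n\ge3}H_n(U,\dots,U)$. The form $H_n$ is the symmetrization of a combination of chains whose coefficients have absolute sum at most $C^n$. The operators belong to a fixed finite set of Fourier multipliers of class $S^0$.*

*Proof.* Put $y=z+(1+z)\eta$. The Dirichlet integral becomes $((I+\mathsf A)\nabla_{x,z}\varphi,\nabla_{x,z}\varphi)$. The matrix $\mathsf A$ is polynomial in $z$, analytic in $(\eta,\nabla\eta)$, and zero when $(\eta,\nabla\eta)=0$.

Let $EU$ be the gradient of $\cosh((1+z)|D|)(\cosh|D|)^{-1}\psi$. Then $E$ has a symbol in $S^0$. Let $\mathcal P$ be the orthogonal projection on gradients of functions vanishing at $z=0$. In the bases $\sin k_jz$, $\cos k_jz$, with $k_j=(j+\frac12)\pi$, it is the projection on $(i\xi,k_j)$. So it also has a symbol in $S^0$.

The minimizing gradient is $(I+\mathcal P\mathsf A)^{-1}EU$. Hence

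$$(\psi,G(\eta)\psi)=(\psi,G_0\psi)+\sum_{j\ge0}(-1)^j\big(\mathsf A(\mathcal P\mathsf A)^jEU,EU\big).$$

Now expand $\mathsf A$ and the area integrand in power series. ∎

Let $\mathcal N=\sum_{n\ge2}\mathcal N_n$ be the gradient of $\sum H_n$, and let $\mathcal N^m$ be its Taylor polynomial of degree $m$. The system reads

$$\partial_tU=\mathcal J(U+\mathcal N(U)),\qquad \mathcal J=-\frac{\omega(D)}{|D|}\begin{pmatrix}0&\operatorname{div}\\ \nabla&0\end{pmatrix},$$

or equivalently $i\partial_tu=\omega(D)(u+\mathcal N(u))$. The symbol of $\mathcal J$ is smooth. The Sobolev product rules give, for $r\ge0$,

$$\|\mathcal N_n(f_1,\dots,f_n)\|_{H^r}\le C_r^n\|f_1\|_{H^r}\prod_{j\ge2}\|f_j\|_{H^{\max(r,2)}},\qquad \|\mathcal N(U)\|_{H^r}\lesssim\|U\|_{H^2}\|U\|_{H^r}.\tag{2.1}$$

The next estimate is proved in the appendix.

**Proposition 2.2.** *There is $\varepsilon_1>0$ such that a solution $U\in C([0,T_1];H^{20})$ with $\|U\|_{H^{29/2}}\le\varepsilon_1$ satisfies $\|U(t)\|_{H^{15}}\le C(1+t+\|U(0)\|_{H^{15}})$.*

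## 3. Reductions

### 3.1. An almost empty band

Write $T=\varepsilon^{-M}$ and $\mathbf 1_I=\mathbf 1_I(|D|)$. Sections 3–5 prove the following statement.

**Proposition 3.1.** *Let $m\ge2M+10$, $C_*=(16m)^{6m}$ and $C_{**}>C_*^2$. Let $\delta>0$, and then $\varepsilon$, be small enough. Set $N=\varepsilon^{-\delta}$ and $N'=C_{**}N$. Suppose that $U$ has spectrum in $|\xi|\le4N'$ and satisfies, on $[0,T_1]\subset[0,T]$,*

$$\partial_tU=\mathcal J(U+\mathcal N^m(U))+F,\qquad \|U\|_{L^\infty L^2}+\|F\|_{L^1L^2}\lesssim\varepsilon.$$

*Put $\Theta=\|\mathbf 1_{\ge N'/C_*}U\|_{L^\infty L^2}+\|\mathbf 1_{\ge N'/C_*}F\|_{L^1L^2}$ and*

$$\mathcal D=\|\mathbf 1_{[N,N']}U(0)\|_{L^2}+\|\mathbf 1_{[N,N']}F\|_{L^1L^2}+\Theta^2+\varepsilon^m.$$

*Then $\|\mathbf 1_{[C_*N,\,N'/C_*]}U\|_{L^\infty L^2}\le\varepsilon^{-2}T\mathcal D$.*

### 3.2. Scaling and notation

Let $r_0=100mN'$. We take $z=(r_0^{3/2}t,r_0x)$ as new variables, preserve the $L^2_x$ norm, and keep the same letters. All spatial spectra now lie in $|\xi|\le1/10$. As $\varepsilon\to0$, the new $\omega$ tends smoothly to $|\xi|^{3/2}$ away from $0$. Moreover

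$$\mathcal J(0)=0,\qquad|\partial^\nu\mathcal J(\xi)|\le C_\nu(r_0^{-1}+|\xi|)^{3/2-|\nu|}.\tag{3.1}$$

Fix a small absolute $\iota>0$ and let $k_*=10(M+1)$. The other constants are chosen in this order.

1. The number $\kappa$ is given by Lemma 4.2 with $\vartheta=1/2$.
2. Starting from the constant $\mu_{k_*}=N/r_0$, we choose $\mu_{k+1}\gg\mu'_k\gg\mu_k$ down to $k=0$. Each is a sufficiently small multiple of the square of the preceding one.
3. We choose $C_1$ large, $c_0$ small, $\Gamma$ large, and a small dyadic $K_0$.
4. We choose $\delta$ so that each of the finitely many powers of $r_0$ occurring below is at most $\varepsilon^{-\iota}$.

Constants in $\lesssim$ and $\sim$ may depend on these choices. We write $A\lessapprox B$ for $A\lesssim\varepsilon^{-C\iota}B$ with $C$ absolute.

For a time scale $1\le\tau\le\varepsilon^{-M-1}$, set $\|f\|_p=\sup_{|I|=\tau}\|f\|_{L^p(I\times\mathbf R^2)}$, and define $L^1_\tau L^2$ likewise. Fix an even $\phi\sim\langle z\rangle^{-10}$ with integral $1$, spectrum in the unit ball and $|\nabla\phi|\lesssim\phi$. Put

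$$\phi_r=r^{-3}\phi(\cdot/r),\qquad \rho_r=\phi_r*\rho,\qquad f^*=(\phi*|f|^2)^{1/2}.$$

For $\rho\ge0$, the function $\rho_r$ varies by a bounded factor on balls of radius $r$. Also $(\rho_r)_R\sim\rho_R$ for $r\le R$, and $\rho_r\lesssim r^{-2}\sup_t\int\rho\,dx$.

For dyadic $K\le K_0$, let $\theta$ run over the lattice of squares of side $K$ in $\xi$. Let $P_\theta$ be multipliers whose symbols $p_\theta$ are translates of one real bump, with $\sum p_\theta^2=1$. Bessel's inequality gives the *local orthogonality* estimate

$$\sum_\theta|P_\theta f|^2\lesssim K^2\langle Kx\rangle^{-20}*_x|f|^2.\tag{3.2}$$

The same holds for smooth partitions into cubes of the space-time frequency $\zeta=(\sigma,\xi)$.

A *multilinear expression* is a superposition of products of translates of its arguments and their conjugates, against a measure whose moments, up to a large fixed order, are $O(r_0^C)$. If the arguments have bounded space-time spectrum, it is $\lessapprox\prod f_j^*$ pointwise.

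### 3.3. Elimination of the elliptic part

Extend $U$ by zero outside $[0,T_1]$. Then $(\partial_t-\mathcal J)U=\mathcal J\mathcal N^m(U)+f$, where $f$ is $F$ plus two Dirac masses in time.

Let $0\le\chi\le1$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, with $\sqrt{1-\chi^2}$ smooth. Set $L=i\partial_t-\omega(D)$ and $Q=\chi(L/c_0)$. At stage $k$ we use

$$Y=\chi(D_t/\mu_k)\chi(|D|/\mu_k)U,\qquad W_k=Q\big(1-\chi(|D|/\mu_k)\big)u.$$

On the spectrum of $U-Y-W_k$ the operator $\partial_t-\mathcal J$ is invertible. So

$$U=Y+W_k+Z+\mathcal G\mathcal J\mathcal N^m(U),\qquad Z=\mathcal Gf,$$

where $\mathcal G$ is a convolution with a bounded, rapidly decreasing kernel. In particular $\|Z\|_{L^1L^2\cap L^\infty L^2}\lessapprox\varepsilon$. Repeated substitution gives the next lemma.

**Lemma 3.2.** *A multilinear expression of degree $n\ge2$ in $U$ is a finite sum of multilinear expressions in $Y,W_k,Z$, of degrees between $n$ and $m$, plus a remainder $O(\varepsilon^m)$ in $L^\infty_t(L^1\cap L^2)$.*

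The Hamiltonian is invariant under $u(x)\mapsto\bar u(-x)$, and the symbols of $L$ and of our cutoffs are real. Hence, in the expansion of $\mathcal N^m(u)$, *the terms containing only $W_k$ and $\overline{W_k}$ have real symbols*.

## 4. Transported densities

### 4.1. A geometric lemma

Velocities satisfy $|v|\le1/2$, and we write $\mathbf v=(1,v)$. Fix a large absolute constant $C_0$.

**Definition 4.1.** The *defect* of $\rho\ge0$ at scale $r$, for the velocity $v$ and the aperture $a$, is

$$b_r(z)=\Big(\rho_r(z)-C_0\inf_{|t|\le r/a}\rho_r(z+t\mathbf v)\Big)_+ .$$

A *family at scale $K$* is a finite family of densities $\rho_\theta$, each with a velocity and an aperture, such that

$$\sup_t\int\sum_\theta\rho_\theta\,dx\lesssim1,\qquad\Big\|\sum_\theta b_{\theta,r}\Big\|_1\lesssim rK^{-2}\quad\text{for dyadic }r\ge1/K.$$

A *stream* is a single density which is a family at scale $K_0$.

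**Lemma 4.2.** *Given $\vartheta>0$ there is $\kappa=\kappa(\vartheta,M,\iota)>0$ such that the following holds. Let $(\rho_\theta)$ and $(\rho'_\theta)$ be families at scale $K$, with $d_\theta=|v_\theta-v'_\theta|\sim K$ and apertures at most $\kappa d_\theta$.*

*(i) For $r\ge1/K$, $\ \|\sum_\theta\rho_{\theta,r}\rho'_{\theta,r}\|_1\lessapprox r^{-1}K^{-2}$.*

*(ii) Let $e$ be a stream with velocity $v_0$ and aperture $a_0$. With $h_\theta=|v_\theta-v_0|$, assume*

$$d_\theta\le h_\theta,\qquad a_0\le\kappa h_\theta,\qquad|(v_\theta-v_0)\wedge(v_\theta-v'_\theta)|\ge\vartheta h_\theta d_\theta .$$

*Assume also that $\sum_\theta(\rho_{\theta,r}+\rho'_{\theta,r})\lesssim\sum_j\varrho_{j,r}$ for $r\geq 1/K$, where the $\varrho_j$ are $O(1)$ streams and (i) applies to each pair $(e,\varrho_j)$. Then, for $r=1/K$,*

$$\Big\|\sum_\theta(e_r\rho_{\theta,r}\rho'_{\theta,r})^{1/2}\Big\|_1\lessapprox K^{-1}.$$

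*Proof.* We omit $\theta$ and take $\kappa$ dyadic. We pass from $r$ to $R=r/(8\kappa)$ as long as $\ell=4R/d\le\tau$ for all $\theta$. Each step costs a factor $C$ which depends only on $\vartheta$. The total cost is $\tau^{\log C/\log(1/8\kappa)}\le\varepsilon^{-\iota}$ for small $\kappa$. The process stops at a scale $r\gtrsim K\tau$.

Let $G_{r,\ell}(z)=\inf_{|t|\le\ell}\rho_r(z+t\mathbf v)$, and define $G'_{r,\ell}$ likewise. Then $\rho_r\le C_0G_{r,\ell}+b_r$.

(i) Put $J(r)=r\|\sum\rho_r\rho'_r\|_1$. Since $\rho_r,\rho'_r\lesssim r^{-2}$, the defects contribute $O(K^{-2})$ to $J(r)$. For $|t|\le R/d$ and $|t'|\le R$,

$$G_{r,\ell}(z)\,G'_{r,\ell}(z)\le\rho_r(z+t\mathbf v)\,\rho'_r(z+(t+t')\mathbf v').$$

Translate $z$ by $t\mathbf v$ and average in $t,t'$. The second factor is then averaged over a planar parallelogram with sides comparable to $R$. That average is at most $C(R/r)\rho'_R$. Hence $J(r)\le CJ(R)+O(K^{-2})$. At the last scale, $J(r)\lesssim\tau/r\lesssim K^{-1}$.

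(ii) We first remove the defects $b^e_r$ of $e$. Add to $e$ the function

$$\sum_{1/K_0\le r\le\tau}r^{-1}\int\langle t/\tau\rangle^{-2}\,b^e_r(\cdot+t\mathbf v_0)\,dt,$$

whose mass is $O(1+\log\tau)$. Convolving the definition of $b^e_r$ with $\phi_r$ shows that the new density satisfies

$$e_r(z)\le Ce_r(z+t\mathbf v_0)\qquad(r\le\tau,\ |t|\le\min(r/a_0,\tau)).\tag{4.1}$$

Only such shifts were used in (i). Therefore $\|e_r\sum(\rho_r+\rho'_r)\|_1\lessapprox r^{-1}$.

Let $E_r(z)$ be the mean of $e_r(z+t\mathbf v)$ over $|t|\le r/d$. Write $G=G_{r,r/d}$, $G'=G'_{r,r/d}$ and

$$I(r)=\Big\|\sum(E_rGG')^{1/2}\Big\|_1 .$$

For these $t$ we have $G(z)\le\rho_r(z+t\mathbf v)$ and $G'(z)\le C\rho'_r(z+t\mathbf v)$. Consequently

$$\Big\|\sum E_r(G+G')\Big\|_1\lessapprox r^{-1}.\tag{4.2}$$

Now use $GG'\le C(G_{r,\ell}G'_{r,\ell}+b_rG'+Gb'_r)$. By (4.2) and Cauchy–Schwarz, the last two terms contribute $\lessapprox K^{-1}$ to $I(r)$.

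For the first term, average the integrand over the points

$$z+t_0\mathbf v_0+t_1\mathbf v+t_2\mathbf v',\qquad|t_0|\le R/4h,\quad|t_1|,|t_2|\le R/4d.$$

Fix $|\bar t|\le R/d$. At such a point, $G_{r,\ell}$ is at most the mean over $|t-\bar t|\le R$ of

$$\rho_r\big(z+t\mathbf v+(0,\ t_0(v_0-v)+t_2(v'-v))\big).$$

This majorant is independent of $t_1$. By the angle condition, its mean in $(t_0,t_2)$ is at most $C\rho_R(z+\bar t\mathbf v)$. In the same way, $G'_{r,\ell}$ has a majorant independent of $t_2$. By (4.1), $E_r$ has a majorant independent of $t_0$ whose mean is at most $CE_R(z)$.

The Loomis–Whitney inequality bounds the mean of the square root of the product by the square root of the product of the means. Taking the infimum over $\bar t$, and over its analogue for $\rho'$, we obtain

$$I(r)\le CI(R)+O(\varepsilon^{-C\iota}K^{-1}).$$

The first step is the same, with $e_r,\rho_r,\rho'_r$ in place of $E_r,G,G'$. At the last scale, Cauchy–Schwarz gives a bound $\lessapprox(\tau/r)^{1/2}\lesssim K^{-1/2}$. ∎

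### 4.2. Waves

**Definition 4.3.** A *wave* is a Hilbert-valued function $W$ with spectrum in $\{\mu_0\le|\xi|\le1/10,\ |\sigma+\omega(\xi)|\le2c_0\}$. Let $b_{\theta,r}$ be the defect of $|P_\theta W|^2$ for the aperture $C_1K$ and the velocity $v_\theta=\nabla\omega(\xi_\theta)$, where $\xi_\theta$ is the center of $\theta$. Set

$$[W]^2=\|W\|_{L^\infty L^2}^2+\|LW\|_2^2+\sup_{K\le K_0,\ r\ge1/K}K^2r^{-1}\Big\|\sum_\theta b_{\theta,r}\Big\|_1 .$$

A *piece* of $W$ is its image under a smooth Fourier multiplier with bounded seminorms.

The scales $r\ge\tau$ are controlled by the first term. The quantity $[W]^2$ is translation invariant, and it is subadditive in $\tau$ and under direct sums. So we may treat several waves as one. Likewise, an average of translates of $|W|^2$ is the squared modulus of a wave obeying the same bound.

A cube $\beta$ of side $K\le K_0$ in $\zeta$ is *admissible* if its distance to $0$ lies between $\Gamma K$ and $10K/K_0$. For $r\ge1/K_0$, a function $V$ with spectrum in the unit ball has a smooth decomposition

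$$V=V_{\rm lo}+\sum_\beta V_\beta.\tag{4.3}$$

Here $V_{\rm lo}$ has spectrum in $|\zeta|\lesssim1/r$, and there are $O(1)$ admissible cubes of each dyadic side in $[1/r,K_0]$.

For a piece $W_1$ and a cube $\gamma$ of side $K$, let $\rho_\gamma=\phi_{1/K}*|P_\gamma W_1|^2$. For admissible $\beta$ of side $K$, put

$$\Sigma_\beta=\sum_{\operatorname{dist}(\gamma',\gamma+\beta)\le10K}(\rho_\gamma\rho_{\gamma'})^{1/2}.$$

**Lemma 4.4.** *Let $\tau\geq 1/K_0$. Let $W_1,W_2,W_3$ be pieces of a wave with $[W]\lesssim1$, and set $\rho=|W_1|^2$.*

*(a) We have*

$$\|\Sigma_\beta\|_2+\|(W_1\cdot\overline{W_2})_\beta\|_2\lessapprox K^{-1/2},\qquad\|\rho-\rho_r\|_2\lessapprox r^{1/2},\qquad\|W_1\|_5\lessapprox1.$$

*(b) Let $e$ be one of the following: $|W_2|^2$, where the spatial spectra of $W_1,W_2$ are $c_0$-separated; or a stream of velocity $0$ whose aperture is at most $\frac\kappa2|\nabla\omega|$ on the spectrum of $W_1$. Then*

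$$\|e\rho_r\|_1\lessapprox r^{-1}\quad(r\ge1),\qquad\|e^{1/2}\rho^{3/2}\|_1\lessapprox1.$$

*(c) Suppose that the three spatial spectra have diameter $O(K_0)$, and that $|\zeta_1\pm\zeta_2\pm\zeta_3|\le10c_0$ for some $\zeta_j=(-\omega(\xi_j),\xi_j)$ above them. Then these spectra are $c_0$-separated, and $\||W_1||W_2||W_3|\|_1\lessapprox1$.*

*Proof.* (a) Take $r=1/K$. Call $\gamma$ *characteristic* if it lies within $10K$ of $\{\sigma=-\omega\}$. Dividing by the symbol of $L$ and using local orthogonality, we see that the pairs containing a non-characteristic cube contribute to $\Sigma_\beta$ at most

$$CK^{-1}(\phi_r*|LW|^2)^{1/2}\rho_r^{1/2}.\tag{4.4}$$

This is bounded in $\|\cdot\|_2$.

For a characteristic cube, $\rho_\gamma$ is dominated by the functions $\rho_{\theta,r}=\phi_r*|P_\theta W|^2$ with $\theta$ near its projection. Square the remaining sum and apply $2ab\le a^2+b^2$, always pairing cubes which are far apart. The result is $\lesssim\sum\rho_{\theta,r}\rho_{\theta',r}$, summed over $\operatorname{dist}(\theta,\theta')\ge\Gamma K/4$.

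Group these pairs by distance into pairs of squares of side $K_1\in[K,K_0]$, using (3.2). For large $\Gamma$, Lemma 4.2(i) applies and bounds the total by $\sum_{K_1}KK_1^{-2}\lesssim K^{-1}$. This proves the estimate for $\Sigma_\beta$, and that for the product follows.

Now apply (4.3) to $\rho$ with $r=\tau$. We have

$$\|\rho_\beta\|_2\lessapprox K^{-1/2},\qquad\|\rho_\beta\|_\infty\lesssim K^2,\qquad\|\rho_{\rm lo}\|_2\lesssim\tau^{-1/2}.$$

Interpolation gives $\|\rho\|_{5/2}\lessapprox1$. Summing $\min(1,rK)K^{-1/2}$ gives the bound for $\rho-\rho_r$.

(b) The first bound is Lemma 4.2(i) for squares of side $K_0$. For the second, telescope over dyadic scales:

$$\rho^{3/2}\lesssim\rho_\tau^{3/2}+\sum_{1\le r\le\tau}|\rho_r-\rho_{2r}|\,\rho_r^{1/2}.$$

Multiply by $e^{1/2}$, and use Cauchy–Schwarz, (a) and the first bound.

(c) For $\omega=|\xi|^{3/2}$, a resonance has the form $c=a+b$, $\omega(c)=\omega(a)+\omega(b)$. This forces $a\wedge b\ne0$. With $v=\nabla\omega$,

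$$v(a)\wedge v(b)+v(b)\wedge v(c)+v(c)\wedge v(a)=\frac94\,(a\wedge b)\,\frac{|c|^{1/2}-|a|^{1/2}-|b|^{1/2}}{(|a||b||c|)^{1/2}}\ne0.$$

By compactness, for small $c_0$ our three velocities form a triangle whose sides and angles are bounded below in terms of $\mu_0$. For small $K_0$, Lemma 4.2(ii) applies, with $d$ the shortest side. ∎

## 5. Induction on the time scale

Let $\tau_k=\varepsilon^{-k/10}$ and $\mathsf m=\phi*(|Y|^2+|W_k|^4)$. The induction hypothesis is the following.

> $(\mathcal H_k)$ For $\tau=\tau_k$, we have $[W_k]\lesssim\varepsilon$ and $\mathsf m\lesssim\varepsilon^{-\iota}e$, where $\varepsilon^{-2}e$ is a stream of velocity $0$ and aperture $C_0\mu_k^{1/2}$.

It holds for $k=0$ with $e=\mathsf m$, since a defect is at most the smoothed density itself. Assume $(\mathcal H_k)$ and take $\tau=\tau_{k+1}$. By subadditivity in $\tau$, the bounds on $W_k$ and on the stream hold with $\varepsilon$ replaced by $\alpha=\varepsilon^{19/20}$.

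### 5.1. The source terms

Let $P,P'$ be smooth real radial multipliers. Assume that $P$ is supported in $[a,b]$, where $\mu_{k+1}\le a<b\le\infty$. Assume that $P'=1$ on $[a/8m,8mb]$ and $P'=0$ below $a/16m$. Put $W=QPu$ and $W'=QP'u$.

Suppose that $W'$ is a piece of a wave $W''$, and that

$$[W'']+\|P'u\|_{L^\infty L^2}+\|P'F\|_{L^1L^2}\le X.$$

If $b<\infty$, assume $8mb\ge N'/(C_*r_0)$. If $b=\infty$, read $\Theta=0$ below.

**Lemma 5.1.** *We have $QP\omega(D)\mathcal N^m(u)=\mathcal F^\sharp+\mathcal F^\flat$, where*

$$\|\mathcal F^\flat\|_{L^1_\tau L^2}\lessapprox\varepsilon X+\tau(\Theta^2+\varepsilon^m),\qquad\|\mathcal F^\sharp\|_2\lessapprox\alpha X.$$

*Moreover, for $K\le K_0$ and $1/K\le r\le\tau$,*

$$\big|\phi_r*\operatorname{Im}(\overline{P_\theta W}\,P_\theta\mathcal F^\sharp)\big|\lessapprox\frac1{Kr}\,\phi_r*\big(\mathsf m_r^{1/2}\,|P_\theta W|\,g_\theta\big)+f_\theta,\tag{5.1}$$

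*with $\sum g_\theta^2\le K^2\phi(t,Kx)*|W'|^2$ and $\|\sum f_\theta\|_1\le\alpha X^2/K$.*

*Proof.* *Step 1: the remainder.* Expand by Lemma 3.2 and split each argument with $P'$ and $1-P'$. A nonzero term has either an argument carrying $P'$ or two arguments of frequency above $8mb$. Put into $\mathcal F^\flat$ the terms with no $P'$, the terms containing $Z$, and the remainder. Hölder's and Bernstein's inequalities give the stated bound.

Each term of $\mathcal F^\sharp$ now has one argument $W'$, and its other arguments are $Y$ or pieces of $W_k$. We apply Lemma 4.4 to the direct sum of $W_k/\alpha$, $W''/X$ and their translates.

*Step 2: absolutely convergent terms.* Localize the wave arguments and the output of a term $\mathcal F$ to squares of side $K_0$. There are $O(K^{-2})$ squares $\theta$. By Cauchy–Schwarz, (3.2) and Jensen's inequality,

$$\Big\|\sum_\theta|P_\theta W||P_\theta\mathcal F|\Big\|_1\lesssim K^{-1}\big\||\widetilde W||\mathcal F|\big\|_1.\tag{5.2}$$

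Here $|\widetilde W|^2$ is an average of translates of the squared modulus of a piece of $W$, localized near the output square. The last norm is $\lessapprox\alpha X^2$ in the following cases.

- *Degree two, without $Y$.* Use Lemma 4.4(c).
- *Degree at least four.* Use $\|e|W'|^2\|_1\lessapprox\alpha^2X^2$ and the $L^5$ bound.
- *Degree three, with an argument $Y$.* Consider the argument other than this $Y$ and $W'$. If it is $Y$, or has frequency at most $2\mu'_k$, use the first bound of Lemma 4.4(b). Otherwise use the second.
- *Degree three, without $Y$, when the four squares have diameter at least $10c_0$.* They split into two $c_0$-separated groups. Use Lemma 4.4(b).

The estimate of $\|\mathcal F^\sharp\|_2$ is simpler. Every term contains $YW'$, or two separated waves, or three waves, and waves are bounded in $L^6$.

*Step 3: the remaining terms are potentials.* The product $Y\overline{W'}$ is killed by $QP$. The same is true of cubic terms with four close frequencies, except those of type $W'\overline{W'}W'$. So two terms remain.

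The first has type $YW'$. When the frequency of $Y$ is zero, its symbol is real, because the Hessian of $H_3$ is symmetric. The second has type $W'\overline{W'}W'$, and its symbol is real by §3.3.

Apply Taylor's formula, at zero frequency of $Y$ in the first case and on the diagonal $\zeta_1=\zeta_2=\zeta_3$ in the second. We obtain terms of two types:

- (I) $V\,n(D_z)W$, with $V$ and $n$ real;
- (II) superpositions of products of $\partial_{z_j}V$ with a translate of $W'$.

Up to translations, $V$ is a component of $Y$ or a product $W'\overline{W'}$. Translations cost polynomial factors, which the kernels absorb. In particular $\phi_r*|V|^2\lesssim\mathsf m_r$.

*Step 4: a bound on the potentials.* Let $\beta$ be admissible of side $K'$. Form $\Sigma_\beta$ from a piece of a normalized wave with spectrum in $|\xi|\ge a/16m$. We claim that

$$\|V_\beta\Sigma_\beta\|_1\lessapprox\alpha/K'.\tag{5.3}$$

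For $V=W'\overline{W'}$ this follows from Lemma 4.4(a), since $W'$ is also a piece of $W_k$.

Let $V$ be a component of $Y$, so that $|V_\beta|^2\lessapprox e_{1/K'}$. The contribution of (4.4) is handled by Lemma 4.4(b). Consider two characteristic cubes, above $\xi$ and $\xi+\xi'$. Here $|\xi'|\le4\mu_k\ll|\xi|$.

If $|\xi\cdot\xi'|\le\frac12|\xi||\xi'|$, the difference of the two velocities is transversal to $\nabla\omega(\xi)$. Lemma 4.2(ii) applies with $v_0=0$ and $\vartheta=1/2$, and gives (5.3) for these pairs.

Otherwise the time frequency on $\beta$ is at least $\frac14|\xi|^{1/2}|\xi'|$ in modulus. By (3.1), $|\mathcal J|\le C\mu_k^{1/2}|\xi'|$ there. So $\partial_t-\mathcal J$ is elliptic on $\beta$, and

$$|V_\beta|\lesssim\phi_{1/K'}*\big(|(\mathcal N^m(U))_\beta|+|f_\beta|/K'\big).$$

Expand $\mathcal N^m(U)$ by Lemma 3.2. The resulting terms fall into two groups.

The first group consists of $f_\beta/K'$, the terms $W_k\overline{W_k}$, those with three waves, those with $Z$, and the remainder. Their contribution has $\|\cdot\|_2\lessapprox\alpha K'^{-1/2}$, and we pair it with $\|\Sigma_\beta\|_2$.

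In every other quadratic term, the support of $\widehat Y$ forces the waves to have frequency below $\mu'_k$. Every other term of higher degree contains $Y$ and is $\lessapprox e$. For this second group we use $\Sigma_\beta\lesssim\rho_{1/K'}$ and Lemma 4.4(b). This proves (5.3).

*Step 5: conclusion.* Decompose $V$ by (4.3). We have $|V_{\rm lo}|+r|\nabla_z V_{\rm lo}|\lesssim\mathsf m_r^{1/2}$. For type (II), this bounds the contribution of $V_{\rm lo}$ by the first term of (5.1). For type (I), the imaginary part leaves only the commutators

$$[P_\theta,V_{\rm lo}]\qquad\text{and}\qquad[n(D_z),\ \phi_r(z-\cdot)V_{\rm lo}].$$

They gain $1/(Kr)$ and $1/r$, and give the same bound. In both cases only the part of $W'$ within $O(K)$ of $\theta$ enters, so (3.2) gives the estimate on $g_\theta$.

For $V_\beta$, with $\beta$ of side $K'$, split the two wave factors into cubes $\gamma,\gamma'$ of side $K'$. Convolution with $\phi_r$ retains only the pairs which occur in $\Sigma_\beta$.

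If $K'>K$, each cube lies above $O((K'/K)^2)$ squares $\theta$. The argument of (5.2) bounds the sum over $\theta$ by $(K'/K)\|V_\beta\Sigma_\beta\|_1X^2$.

If $K'\le K$, each cube lies above $O(1)$ squares. Type (II) carries a factor $K'$. For type (I), the symbol of the imaginary part is a constant times

$$p_\theta(\xi_2)\,p_\theta(\xi_1+\xi')\,n(\zeta_1)-p_\theta(\xi_1)\,p_\theta(\xi_2-\xi')\,n(\zeta_2),$$

where $\xi'$ is the spatial frequency of $V$. It vanishes for $\xi'=0$, $\zeta_1=\zeta_2$. On our cubes it is therefore $K'/K$ times a symbol adapted to the scale $K'$, and we get the same bound.

Finally, use (5.3) and sum over the $O(\log\tau)$ cubes $\beta$. ∎

**Corollary 5.2.** *Under the same assumptions,*

$$[W]\lesssim\|Pu\|_{L^\infty L^2}+\|PF\|_{L^1L^2}+\varepsilon^{2/5}X+\varepsilon^{-C\iota}\tau(\Theta^2+\varepsilon^m).$$

*Proof.* We have $LW=\mathcal F^\sharp+\mathcal F^\flat+iQPf$, which gives the bound on $\|LW\|_2$.

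Let $\rho_{\theta,r}=\phi_r*|P_\theta W|^2$. Near $\theta$, the symbol $\omega$ differs from its affine part by $O(K^2)$. Commuting this difference with $\phi_r$ costs $O(K/r)$. The first term of (5.1) is at most

$$\frac Kr\rho_{\theta,r}+\frac{C\varepsilon^{-C\iota}}{K^3r}\,\phi_r*(\mathsf m_rg_\theta^2).$$

By Lemma 4.4(b), the sum over $\theta$ of the last terms has norm $\lessapprox\alpha^2X^2K^{-3}r^{-2}\le\alpha^2X^2/K$.

Thus, for a suitable $C_1=C_1(\mu_0)$,

$$|(\partial_t+v_\theta\cdot\nabla)\rho_{\theta,r}|\le\frac{C_1K}r\rho_{\theta,r}+\tilde f_\theta,$$

where

$$\Big\|\sum\tilde f_\theta\Big\|_1\lesssim\varepsilon^{-C\iota}\frac{\alpha X^2}K+\|W\|_{L^\infty L^2}\|\mathcal F^\flat+iQPf\|_{L^1_\tau L^2}.$$

Gronwall's lemma over a time $r/(C_1K)$ gives $\|\sum b_{\theta,r}\|_1\lesssim(r/K)\|\sum\tilde f_\theta\|_1$. ∎

### 5.2. The energy of the slow waves

**Lemma 5.3.** *$(\mathcal H_k)$ implies $(\mathcal H_{k+1})$.*

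*Proof.* Write $\mu=\mu_{k+1}$ and $P_s=\chi(|D|/\mu)$. Corollary 5.2, with $P=1-P_s$, $W''=W_k$ and $X=C\alpha$, gives $[W_{k+1}]\lesssim\varepsilon$.

Put $\rho=|W_k|^2$ and $E=|P_sU|^2+\varepsilon^{-1}\rho^2$. The new density will be $E_{r_0}$. It has mass $O(\varepsilon^2)$ and dominates the new $\mathsf m$ up to a factor $Cr_0^3$. We claim that, for $r_0\le r\le\tau$,

$$\big|\partial_t\,\phi_r*|P_sU|^2\big|\le C\mu^{1/2}r^{-1}E_r+f_r,\qquad\|f_r\|_1\lesssim\varepsilon^2,\tag{5.4}$$

with $C$ absolute.

By (3.1), the kernel of $\mathcal J\chi(|D|/2\mu)$ has first moment $O(\mu^{1/2})$ and decays rapidly beyond the distance $r_0$. Since $\mathcal J$ is skew-adjoint, the linear term satisfies (5.4). So does the contribution of $f$.

For the nonlinear term, write $\mathcal N$ for $\mathcal N^m(U)$. Let $\equiv$ denote equality modulo measures of norm $O(\varepsilon^2)$ and space-time divergences of multilinear expressions of degree at least three in $U$. Multipliers can be transposed modulo $\equiv$. Skew-adjointness of $\mathcal J$ and symmetry of the $H_n$ then give local conservation of energy:

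$$U\cdot\mathcal J\mathcal N\equiv-\mathcal J(U+\mathcal N)\cdot\mathcal N\equiv-\partial_tU\cdot\mathcal N\equiv0.$$

Now take $P=(1-P_s^2)^{1/2}$ and split $1=P_s^2+P^2Q^2+P^2(1-Q^2)$. We have

$$P^2(1-Q^2)u=P^2(1-Q^2)L^{-1}(\omega(D)\mathcal N+if).$$

The multiplier on the right is real, so this part contributes $\equiv0$. Hence, with $W=QPu$,

$$P_sU\cdot P_s\mathcal J\mathcal N\equiv-\sum_\theta\operatorname{Im}\big(\overline{P_\theta W}\,P_\theta(\mathcal F^\sharp+\mathcal F^\flat)\big)\qquad(K=K_0).$$

Apply Lemma 5.1. The first term of (5.1) is

$$\lessapprox r^{-1}\mathsf m_r^{1/2}(\phi_r*\rho^2)^{1/2}\lesssim\varepsilon^{1/2}r^{-1}E_r.$$

The other terms have norm $\lessapprox\alpha^3$.

It remains to treat the divergences, which we expand by Lemma 3.2.

- Terms containing $Z$, and the remainder, have norm $\lessapprox\varepsilon^3$.
- Cubic terms in $W_k$ are resonant after convolution with $\nabla\phi_r$. By Lemma 4.4(c) they have norm $\lessapprox\alpha^3$.
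- All other fluxes are $\lessapprox\varepsilon Y^{*2}+Y^*W_k^{*2}+W_k^{*4}$. They contribute $\lessapprox\varepsilon^{1/2}r^{-1}E_r$.

This proves (5.4).

Let $r'=r\mu^{-1/2}$ and $E'=|P_sU|^2+\varepsilon^{-1}\rho_{r'}^2$. Then $E_r\le2E'_r+h$ and $E'_r\le2E_r+h$, where $h=2\varepsilon^{-1}\phi_r*(\rho-\rho_{r'})^2$. By Lemma 4.4(a), $\|h\|_1\lessapprox r\alpha^4/\varepsilon$, so $\|h\|_1\lesssim r\varepsilon^2$.

Since $|\partial_t\rho_{r'}|\le C\rho_{r'}/r'$, estimate (5.4) gives $|\partial_tE'_r|\le C(E'_r+h)/r'+f_r$. By Gronwall's lemma, the defect of $E_{r_0}$ at scale $r$ has norm $O(r\varepsilon^2)$. For $r<r_0$, the defect either vanishes, when $r'\le r_0$, or is controlled at the comparable scale $r_0$. ∎

### 5.3. End of the proof of Proposition 3.1

By induction $(\mathcal H_{k_*-1})$ holds. Take $\tau=\varepsilon^{-M-1}$, which exceeds the rescaled $T_1$. For $P$ as in §5.1, we estimate the variation of $\|Pu\|_{L^2}^2$ between $0$ and $T_1$. Apart from the contribution of $F$, it equals

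$$2\operatorname{Im}\iint\overline{Pu}\;P\omega(D)\mathcal N^m(u).$$

Insert $1=Q^2+(1-Q^2)$. As in §5.2, the second part leaves only a pairing with $Pf$, which is $\lessapprox X(\varepsilon X+\Theta^2)$. The first part is $2\operatorname{Im}\iint\overline W(\mathcal F^\sharp+\mathcal F^\flat)$.

To bound the term with $\mathcal F^\sharp$, integrate (5.1) with $K=K_0$ and $r=\tau^{1/2}$. Since $\mathsf m_r\lesssim\varepsilon^2r^{-2}$, the region $|t|\le2\tau$ contributes $\lessapprox\alpha X^2$. The complement contributes less, by the decay of $\phi$ and the rapid decay of $W$ outside $[0,T_1]$.

The same argument applies with any earlier final time. Let $x(P)$ be the supremum, over these final times, of

$$[QPu]+\|Pu\|_{L^\infty L^2}+\|PF\|_{L^1L^2}.$$

In the original frequencies, choose $P_j$ supported in $[(16m)^jN,(16m)^{-j}N']$ and equal to $1$ on this interval shrunk by a factor $2$ at each end. Together with Corollary 5.2, the estimate just proved gives

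$$x(P_{j+1})\le\varepsilon^{1/3}x(P_j)+\varepsilon^{-C\iota}\tau\mathcal D,\qquad0\le j\le6m-2.$$

Trivially $x(P_0)\lesssim\tau^{1/2}\varepsilon$. Iteration proves the proposition. ∎

## 6. Conservation of wave action

We return to the original variables. The following linear estimate will control the frequencies above the band.

**Lemma 6.1.** *Let $1\le b\le T$ and $n=4M+3$. Let $\Pi$ be a radial frequency projection on whose range $\omega\ge2nb$. Let $B(t)=\Pi B(t)\Pi$, $t\in\mathbf R$, be real-linear and symmetric, with time spectrum in $[-b,b]$. Assume that its norms on $L^2$ and $H^2$ are at most $\varepsilon^{1/2}$, and that $\int\|B'(t)\|_{L^2\to L^2}\,dt<\infty$.*

*If $w=\Pi w$, $F=\Pi F$ and $i\partial_tw=\omega(D)(w+Bw+F)$ on $[0,T_1]\subset[0,T]$, then*

$$\|w\|_{L^\infty H^{-4}}\lesssim T^2\big(\|w(0)\|_{H^2}+\|F\|_{L^\infty H^2}\big).$$

*Proof.* Subtracting a free wave, we may assume $w(0)=0$. Extend $F$ by zero, and $w$ by zero for $t<0$. For $t>T_1$, extend $w$ as a weak solution bounded in $L^2$. Such a solution is obtained by truncating $\omega$, because $(w+Bw,w)'=(B'w,w)$ when $F=0$.

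Put $\nu=1/T$ and $W=e^{-\nu t}w$, and rename $e^{-\nu t}F$ as $F$. With $G=W+BW+F$, the equation reads

$$\omega\widehat G=-(\sigma-i\nu)\widehat W.\tag{6.1}$$

Below, norms are taken in $L^2(\mathbf R^3)$ unless indicated. Set

$$S=\mathbf 1_{|D_t|>2b},\qquad\mathcal A=\|S|D_t|^{-1/2}W\|,\qquad y_j=\|\mathbf 1_{|D_t|\le jb}W\|.$$

For $j\le n$, ellipticity in (6.1) gives $y_j\lesssim\varepsilon^{1/2}y_{j+1}+\|F\|$. Since $y_n\lesssim y_3+b^{1/2}\mathcal A$, we obtain

$$y_3\lesssim\nu\mathcal A+\|F\|.\tag{6.2}$$

By (6.1), $\sigma\operatorname{Im}(\widehat G\overline{\widehat W})+\nu\operatorname{Re}(\widehat G\overline{\widehat W})=0$. Therefore, with $\mathsf H=i\operatorname{sgn}D_t$,

$$\nu\,(G,S|D_t|^{-1}W)=-(G,\mathsf HSW).\tag{6.3}$$

The operator $B$ moves $|\sigma|$ by at most $b$. So the left side of (6.3) is at least $\nu\mathcal A^2/2-C\nu(y_3^2+\|F\|^2)$.

For the same reason, $B$ commutes with $\mathsf H$ on the range of $S$. As $\mathsf H$ is skew-adjoint, $(W+BSW,\mathsf HSW)=0$. Next, $|(B(1-S)W,\mathsf HSW)|\le y_3^2$. Finally, (6.1) gives

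$$\|SW\|_{L^2H^{-2}}\lesssim\|S|D_t|^{-1}G\|\lesssim\mathcal A+y_3+\|F\|,$$

which bounds $(F,\mathsf HSW)$.

With (6.2), these estimates yield $\mathcal A+\|W\|_{L^2H^{-2}}\lesssim T\|F\|_{L^2H^2}$. Since $B$ is bounded on $H^{-2}$, integrating the equation in time concludes the proof. ∎

## 7. Return to the water wave system

We prove Theorem 1.1. Take $A=100M$, $m=2A$ and $N_1=C_*N$. The constant $C_{**}=C_{**}(M)$ is fixed in Step 3. Then $\delta$ is chosen small, and $s\ge20+2A/\delta$. In particular $\|\mathbf 1_{\ge N}U(0)\|_{H^2}\le\varepsilon^{2A}$.

Assume that on $[0,T_1]\subset[0,T]$,

$$\|U\|_{H^{29/2}}\le\varepsilon_1,\qquad\|\mathbf 1_{\ge N_1}U\|_{H^2}\le\varepsilon^A.\tag{7.1}$$

We improve both bounds.

*Step 1.* Conservation of $H$ gives $\|U\|_{L^2}\lesssim\varepsilon$, and Proposition 2.2 gives $\|U\|_{H^{15}}\lesssim T$. By interpolation, for small $\delta$,

$$\|U\|_{H^{29/2}}\lesssim N^{15}\varepsilon+T\varepsilon^{A/26}\ll\varepsilon^{1-1/M}.$$

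*Step 2.* Put $U_1=\mathbf 1_{<N_1}U$ and $\widetilde U=\chi(|D|/2N')U$. The function $\widetilde U$ solves the equation of Proposition 3.1 with

$$F=\mathcal J\big(\chi(|D|/2N')\mathcal N(U)-\mathcal N^m(\widetilde U)\big).$$

Expand around $U_1$, using (2.1). Up to an error $O(\varepsilon^m)$, the terms of order zero cancel. The terms linear in $U-U_1$ have frequency above $N'$. Thus, uniformly in time,

$$\|F\|_{L^2}\le\varepsilon^{A-1},\qquad\|\mathbf 1_{\le N'}F\|_{L^2}\le\varepsilon^{2A-1}.$$

With $N_2=N'/C_*$, Proposition 3.1 gives

$$\|\mathbf 1_{[N_1,N_2]}U\|_{H^2}\le\varepsilon^{2A-3M-5}.\tag{7.2}$$

*Step 3.* Up to $O(\varepsilon^A)$, the function $U_1$ solves $\partial_tU_1=\mathcal J\mathbf 1_{<N_1}(U_1+\mathcal N^m(U_1))$. Extend it to all times by this truncated Hamiltonian flow. It remains $O(\varepsilon)$ in $L^2$.

Invert $\partial_t-\mathcal J$ on $|\sigma|\ge2\omega(N_1)$ and substitute $2A$ times, as in §3.3. This produces an approximation of $U_1$, within $O(\varepsilon^A)$ in $L^\infty L^2$, whose time spectrum lies in $|\sigma|\le C(M)N^{3/2}$. Multiply it by $h(\varepsilon^{2A}t)$, where $h$ is a real band-limited Schwartz function with $h(0)=1$. Call the result $U_2$.

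Put $\Pi=\mathbf 1_{>N_2}$, $B=\Pi\,d\mathcal N^m(U_2)\,\Pi$ and $w=\Pi u$. If $C_{**}$ is large enough, Lemma 6.1 applies. We have $\Pi\mathcal N^m(U_1)=0$. So by (7.1) and (7.2), the source $\Pi\mathcal N(u)-Bw$ is $O(\varepsilon^{2A-3M-5})$ in $H^2$. Therefore

$$\|w\|_{H^2}\le\|w\|_{H^{-4}}^{2/3}\|w\|_{H^{14}}^{1/3}\lesssim\varepsilon^{\frac23(2A-5M-5)}\ll\varepsilon^A.$$

Together with (7.2), this improves the second bound in (7.1).

By continuity and §2.1, the solution exists and satisfies (7.1) on $[0,T]$. The estimates of the theorem follow from Step 1 and from $N_1\le\varepsilon^{-1/M}$. ∎

## 8. Appendix: proof of Proposition 2.2

By (2.1) and induction, $\|\partial_t^ju\|_{H^{(29-3j)/2}}\lesssim\varepsilon_1$ for $j\le10$. For $w=\partial_t^{10}u$, the same induction gives

$$\|w-(-i\omega(D))^{10}u\|_{L^2}\lesssim\varepsilon_1\|u\|_{H^{15}}.$$

It therefore suffices to bound $\|w\|=\|w\|_{L^2}$, knowing that $\|w\|_{H^{-1/2}}\lesssim1$.

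**Energy.** Let $B=d\mathcal N(u)$. Then $i\partial_tw=\omega(D)(w+Bw+f)$, with

$$\|f\|_{H^1}+\|\partial_tf-10B'w\|\lesssim1.$$

Hence $\mathcal E=\frac12(w+Bw,w)+(f,w)$ satisfies

$$\mathcal E'=\tfrac{21}2(B'w,w)+O(\|w\|).\tag{8.1}$$

Below we cut off the frequencies $|\xi|\le1$ on both sides of $B$. This costs $O(1+\|w\|)$ in all the estimates.

Write $B=B_3+B_4$, where $B_3$ comes from $H_3$. The operator $B_3$ has order $-1/2$. Indeed, its off-diagonal entries have that order by counting derivatives. Its diagonal entry has order at most $-1$, by the cancellation in $\operatorname{div}\eta\nabla+G_0\eta G_0$. The coefficients have more than ten derivatives, so $B_3'$ has the same order, as does the commutator of $B_3$ with a smooth bounded vector field.

**A weighted bound.** Set

$$\mathsf e=\sum_{|\nu|\le3}\big(|\partial^\nu U|^2+|\partial^\nu\partial_tU|^2\big),\qquad\varrho=\langle x\rangle^{-3}*_x\mathsf e .$$

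Write $\|\cdot\|_\varrho$ for the norm of $L^2(\varrho\,dx)$. We have $\varrho\lesssim\varepsilon_1^2$ and $\varrho(x)\lesssim\langle x-y\rangle^3\varrho(y)$.

Pseudodifferential operators of order $0$ are therefore bounded on $L^2(\varrho^j\,dx)$ for $|j|\le1$. They also preserve bounds of the form $\|a\|_{H^2(B(y,1))}\lesssim\varrho(y)^{j/2}$ for $j=0,1,2$. The functions $U$, $\nabla U$ and $\partial_tU$ satisfy such a bound with $j=1$.

Consider a chain of length $n\ge4$ with two arguments equal to $w$ and the others of this kind. It contains at least two factors of size $\varrho^{1/2}$, so it is at most

$$C^n\varepsilon_1^{n-4}\|w\|_\varrho^2.\tag{8.2}$$

In particular, (8.1) gives $\mathcal E'\lesssim\|w\|_\varrho^2+\|w\|+1$.

**Local smoothing.** For $j=1,2$, let

$$a_j(y_j)=\int\langle x_j-y_j\rangle^{-3}\mathsf e(x)\,dx\ \ge\ \varrho(y),\qquad\Phi_j(y_j)=\int_{-\infty}^{y_j}a_j.$$

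The fields $\Phi$, $\partial_t\Phi$ and all their spatial derivatives are $O(\varepsilon_1^2)$. Put

$$\mathsf Z=\Phi\cdot\nabla+\tfrac12\operatorname{div}\Phi,\qquad\mathcal M=\tfrac12\big(-i\langle D\rangle^{-3/4}\mathsf Z\langle D\rangle^{-3/4}w,\,w\big).$$

Then $|\mathcal M|\lesssim\|w\|$. With $R_j=\partial_j\langle D\rangle^{-1}$, symbolic calculus gives

$$\mathcal M'=\Big(\big(\mathsf Z+\tfrac34\textstyle\sum_jR_j^*a_jR_j\big)w,\ w+Bw\Big)+O(1+\|w\|).$$

We have $(\mathsf Zw,w)=0$ and $\sum_j\int a_j|R_jw|^2\ge c\|w\|_\varrho^2-C$. Since $(\mathsf Zw,B_3w)=\frac12([B_3,\mathsf Z]w,w)$, the operator $B_3$ contributes $O(\|w\|)$.

For $B_4$, apply $\int\operatorname{div}(\Phi\,\mathcal I)\,dx=0$ to the integrand $\mathcal I$ of each chain. This expresses $2H_n(U,\dots,U,w,\Phi\cdot\nabla w)$ through chains in which $w$ is not differentiated. Each of them contains $\Phi\cdot\nabla U$, or $\operatorname{div}\Phi$, or the commutator of $\Phi\cdot\nabla$ with one multiplier. By (8.2), the total contribution of $B_4$ is $O(\varepsilon_1^2\|w\|_\varrho^2)$.

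Thus $\mathcal M'\ge c\|w\|_\varrho^2-C(1+\|w\|)$ for small $\varepsilon_1$. For suitable constants, $\mathcal E-C\mathcal M+C'$ is comparable to $1+\|w\|^2$, and its derivative is at most $C''(1+\|w\|)$. This proves the proposition. ∎
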